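\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\lct}{\mathop{\rm lct}\nolimits}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\J}{{\cal J}}
\begin{document}

\begin{center}
\large \bf Forms with a small log canonical threshold
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.5cm}

\begin{quote}\small
We describe the homogeneous ideals, generated in degree at most
$d$, whose log canonical threshold is at most $\lambda/d$. For
fixed $\lambda$, with no restriction on $d$ or on the number of
variables, every divisor computing the threshold is pulled back
along a flat map given by boundedly many forms of bounded degree.
The main step is a bound for complements in terms of the coindex
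instead of the dimension. We also obtain a sharp bound for the
number of generators of a multiplier ideal, independent of the
number of variables.

Bibliography: 21 titles.
\end{quote}

\section*{Introduction}

{\bf 0.1. The inverse problem for the log canonical threshold.} We
work over $\CC$. Let $\fa\subset R=\CC[x_1,\dots,x_n]$ be a
non-zero proper ideal. Its log canonical threshold is
$$
\lct(\fa)=\min_E\frac{A(E)}{\ord_E\fa},
$$
where $E$ runs through the prime divisors over $\A^n$ and $A(E)$ is
the log discrepancy. A divisor attaining the minimum is said to
{\it compute} the threshold.

If $\fa$ is generated by forms of degree at most $d$, then
$\lct(\fa)\geqslant 1/d$. We ask which ideals come within a
constant factor of this bound. There is an evident supply of them:
take an ideal in a few variables, substitute forms of low degree
for the variables, and pass to any smaller ideal. We show that
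every example arises in this way, with no loss in the value of the
threshold.

Call a map $g=(g_1,\dots,g_b)\colon\A^n\to\A^b$ {\it admissible} if
$g_1,\dots,g_b$ is a regular sequence of forms of positive degree
generating a prime ideal. Such a map is flat and all its fibres are
integral. So if $E$ is a prime divisor on a non-singular birational
model $B\to\A^b$, its preimage in $\A^n\times_{\A^b}B$ is a prime
divisor $\widetilde E$ over $\A^n$ (see subsection 1.2). We call
$\widetilde E$ the {\it lift} of $E$. For an ideal
$\fb\subset\CC[y_1,\dots,y_b]$ we write $g^*\fb$ for the ideal
which it generates in $R$. Multiplier ideals are denoted by
$\J(\fa^t)$.

{\bf Theorem 1.} {\it For every integer $\lambda\geqslant 1$ there
is a constant $C(\lambda)$ with the following property. Let $n,d$
be arbitrary, and let $\fa\subset R$ be a non-zero ideal, generated
by forms of degree at most $d$, such that
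$$
\lct(\fa)\leqslant\frac{\lambda}{d}.
$$
Then there is an admissible map $g\colon\A^n\to\A^b$ with
$b\leqslant C(\lambda)$ and $\deg g_j\leqslant C(\lambda)$ for all
$j$, such that

{\rm (i)} every divisor computing $\lct(\fa)$ is the lift of a
divisor over $\A^b$,

{\rm (ii)} the smallest ideal $\fb$ with $\fa\subset g^*\fb$
satisfies $\lct(\fb)=\lct(\fa)$,

{\rm (iii)} for every $t\in(0,\lambda/d]$ the ideal $\J(\fa^t)$ is
generated by polynomials in $g_1,\dots,g_b$.}

Since lifting preserves log discrepancies, we get a criterion.

{\bf Corollary 1.} {\it Let $\fa\neq 0$ be generated by forms of
degree at most $d$. The inequality $\lct(\fa)\leqslant\lambda/d$
holds if and only if $\fa\subset g^*\fb$, where $g$ is an
admissible map given by at most $C(\lambda)$ forms of degree at
most $C(\lambda)$, and $\lct(\fb)\leqslant\lambda/d$.}

{\bf Example 0.1.} Linear forms do not suffice. If $Q$ is a
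quadratic form of rank $n\geqslant 3$, then $f=Q^m$ has threshold
$2/\deg f$, computed by the divisor $\{Q=0\}$. This divisor is not
a lift under any linear map to $\A^b$ with $b<n$.

{\bf Example 0.2.} The inclusion $\fa\subset g^*\fb$ cannot be
replaced by an equality. Let
$$
f=\sum_{i=0}^m x_1^ix_2^{m-i}u_i,
$$
where the $u_i$ are general forms of degree $m$. Then $d=2m$ and
$\lct(f)\leqslant 4/d$. These forms depend on at least
$\binom{n+m-1}{m}$ parameters. For fixed $d$ and $C$, the forms of
degree $d$ which are polynomials in $C$ forms of degree at most $C$
depend on $O(n^C)$ parameters. So for $m>C$ and large $n$ the form
$f$ is not among them.\vspace{0.3cm}

{\bf 0.2. Complements and the coindex.} A {\it log canonical place}
of a log canonical pair $(X,\Delta)$ is a prime divisor over $X$
with log discrepancy zero. Boundaries are effective
$\QQ$-divisors. The main ingredient of Theorem 1 replaces a
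boundary with arbitrary denominators by one with a bounded
denominator, keeping all log canonical places.

{\bf Theorem 2.} {\it For every integer $q\geqslant 1$ there is an
integer $N=N(q)\geqslant 1$ with the following property. Let $X$ be
a projective klt variety of any dimension $n\geqslant q$, let $H$
be an ample Cartier divisor with $|H|$ free, and let $(X,\Delta)$
be a log canonical pair such that
$$
-(K_X+\Delta)-(n-q)H
$$
is ample. Then there is a log canonical pair $(X,\Gamma)$ with
$$
N(K_X+\Gamma+(n-q)H)\sim 0,
$$
such that every log canonical place of $(X,\Delta)$ is a log
canonical place of $(X,\Gamma)$.}

One can take for $N(q)$ the constant in Birkar's theorem on
complements in dimension $q$, stated in subsection 3.2. For the
projective space we obtain the following.

{\bf Corollary 2.} {\it Let $(\PP^n,\Delta)$ be log canonical, with
$\deg\Delta\leqslant q\leqslant n$, and let $N=N(q)$. There is an
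effective integral divisor $G$ of degree $N(q+1)$ such that
$(\PP^n,\frac1N G)$ is log canonical and its log canonical places
include those of $(\PP^n,\Delta)$.}\vspace{0.3cm}

{\bf 0.3. Generators of multiplier ideals.} For multiplier ideals
the bounds are explicit, and homogeneity is not needed.

{\bf Theorem 3.} {\it Let $\fa\subset R$ be a non-zero ideal
generated by polynomials of degree at most $d$. Let $t>0$ and
$l=\lfloor td\rfloor$. Then

{\rm (i)} the ideal $\J(\fa^t)$ is generated by at most
$\binom{l}{\lfloor l/2\rfloor}$ polynomials of degree at most $l$,

{\rm (ii)} $\fa$ has at most $(2\cdot 3^l+1)^l$ jumping numbers in
the interval $(0,t]$.}

{\bf Example 0.3.} Take $\fa=(x_1,\dots,x_c)$, $d=1$ and
$t=l\geqslant c$. The ideal $\J(\fa^l)=\fa^{l-c+1}$ needs
$\binom{l}{c-1}$ generators. So the bound for their number in (i)
is attained for every $l\geqslant 1$, with $c=\lfloor
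l/2\rfloor+1$.

Theorem 3 gives a coarser but effective form of Corollary 1.

{\bf Corollary 3.} {\it Let $\fa\neq 0$ be generated by polynomials
of degree at most $d$, and let $\lct(\fa)\leqslant\lambda/d$ for an
integer $\lambda\leqslant d$. Then $\fa\subset I^{\lfloor
d/\lambda\rfloor}$ for a proper ideal $I$ generated by fewer than
$4^{\lambda}$ polynomials of degree less than $2\lambda$.
Conversely, if $\fa\subset I^m$ for a proper ideal $I$ with $b$
generators, then $\lct(\fa)\leqslant b/m$.}

{\bf Proof.} Put $m=\lfloor d/\lambda\rfloor$ and
$I=\J(\fa^{1/m})$. This ideal is proper because
$1/m\geqslant\lct(\fa)$. By subadditivity \cite{DEL} we have
$\fa\subset\J(\fa)\subset I^m$. As $d/m<2\lambda$, Theorem 3 gives
the bounds for the generators. For the converse, use the order of
vanishing along a component of the zero set of $I$, which has
codimension at most $b$. Q.E.D.\vspace{0.3cm}

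{\bf 0.4. The structure of the paper.} In \S 1 we deduce Theorem 1
from Theorems 2 and 3. Theorem 3 is proved in \S 2 and Theorem 2 in
\S 3. The last two sections are independent of each other and of
\S 1.

The results have two limitations. We do not compute the constants
$N(q)$ and $C(\lambda)$. Also, the exact statements (i) and (ii) of
Theorem 1 are proved only for homogeneous ideals, and concern only
the first jumping number: the argument needs a pair which is log
canonical on the whole projective space.\vspace{0.3cm}

{\bf 0.5. Historical remarks.} Lower bounds for the thresholds of
forms were studied, in connection with Fano hypersurfaces, by
Cheltsov and Park \cite{CP} and by Ein and Musta\c{t}\u{a}
\cite{EM}. The result closest to Theorem 1 is due to de Fernex, Ein
and Musta\c{t}\u{a} \cite{dFEM}. If $\fa$ is generated by forms of
degree $d$ and its non-klt locus at the threshold has codimension
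$e$, they show that $\lct(\fa)\geqslant e/d$. When equality holds,
the integral closure of $\fa$ is pulled back by a linear map to
$\A^e$.

In another direction, Ananyan and Hochster \cite{AH} proved that
boundedly many forms of bounded degree lie in a subalgebra
generated by a short regular sequence. Their bound depends on the
degree, and Example 0.2 shows that a small threshold does not
remove this dependence. We do not know of an earlier description of
the ideals with threshold $O(1/d)$ which is uniform in both $n$ and
$d$, nor of a published conjecture predicting one.

The case $q=n$ of Theorem 2 is the consequence of Birkar's theorem
\cite{Bir} used by Blum, Liu and Xu \cite{BLX}; for the local
analogue see \cite{Xu}. On $\PP^n$ it gives a hypersurface whose
degree depends on $n$, which is not enough for Theorem 1. The
lifting of complements by vanishing theorems is due to Shokurov and
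Prokhorov, see \cite{PS}. Figueroa, Filipazzi, Moraga and Peng
\cite{FFMP} lifted complements from strata of small dimension to
get bounds in terms of the coregularity; for general coregularity
their bounds depend on open conjectures. We follow the same plan.
Our stratum is of Fano type, so no conjecture is needed.

Bounding the degree of a locus of high multiplicity by
$L^2$-methods goes back to Bombieri \cite{Bom}. The bound $l$ for
the degrees in Theorem 3 is the analogue of a bound of Blickle,
Musta\c{t}\u{a} and Smith for test ideals \cite{BMS}. What we add
are the bounds for the numbers of generators and of jumps. They
combine Nadel vanishing, the relation between local cohomology and
the largest shift in a resolution \cite{Tr}, and
Boij--S\"oderberg theory \cite{ES,BS}.

In subsection 1.3 we blow up the base of a fibration with
irreducible fibres until the centre of a given valuation lies over
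a divisor. This technique is taken from Pukhlikov
\cite[subsections 1.2, 1.3]{Pu}.


\section{Reduction to a bounded number of variables}

This section derives Theorem 1 from Theorems 2 and 3. We bound the
codimension of log canonical centres (subsection 1.1) and collect
the properties of admissible maps (subsection 1.2). Then we choose
a map $g$ which is smooth at the generic points of these centres
and descend the valuations to its base (subsection
1.3).\vspace{0.3cm}

{\bf 1.1. The codimension of log canonical centres.} Here and in
\S 3 we use the connectedness principle \cite[Theorem 17.4]{K92}:
if $X$ is normal and projective, $\Theta$ is effective and
$-(K_X+\Theta)$ is ample, then the non-klt locus of $(X,\Theta)$ is
connected. The next statement is a variant of the inequality of
\cite{dFEM} for an individual centre.

{\bf Proposition 1.1.} {\it Let $(\PP^n,\Delta)$ be log canonical.
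The centre of any log canonical place has codimension at most
$\deg\Delta$.}

{\bf Proof.} Let $e$ be the codimension. After restricting to a
general linear subspace of dimension $e$, we may assume that $n=e$
and the centre is a point $z$. Suppose that $\deg\Delta<e$.

Let $H_z$ be a general hyperplane through $z$ and $H_0$ a general
hyperplane. For $0<\delta\ll\varepsilon\ll 1$ put
$$
\Theta=(1-\delta)\Delta+\varepsilon H_z+H_0.
$$
The pair $(\PP^e,(1-\delta)\Delta)$ is klt. By Bertini's theorem,
the non-klt locus of $\Theta$ away from $z$ is $H_0$. The given log
canonical place $E$ has log discrepancy $\delta
A(E)-\varepsilon\ord_EH_z<0$ with respect to $\Theta$. So the
non-klt locus is the disjoint union of $z$ and $H_0$. Since
$\deg\Theta<e+1$, this contradicts the connectedness principle.
Q.E.D.\vspace{0.3cm}

{\bf 1.2. Admissible maps.} Let $g\colon\A^n\to\A^b$ be admissible.
As $g_1,\dots,g_b$ is a regular sequence of forms, $R$ is a free
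module over the polynomial ring $\CC[g_1,\dots,g_b]$. In
particular, $g$ is flat and surjective. Fix a basis $(e_\alpha)$
and write each $f\in R$ as
$$
f=\sum_\alpha f_\alpha(g)\,e_\alpha.
$$
The coefficients $f_\alpha$ of all elements $f\in\fa$ generate the
smallest ideal $\fb$ with $\fa\subset g^*\fb$.

For $(c_1,\dots,c_b)\in\A^b$, filter the ring
$R/(g_1-c_1,\dots,g_b-c_b)$ by degree. Again by regularity of the
sequence, the associated graded ring is the domain
$R/(g_1,\dots,g_b)$. Hence every fibre of $g$ is integral.

{\bf Proposition 1.2.} {\it Let $B\to\A^b$ be a birational morphism
with $B$ non-singular, and $E\subset B$ a prime divisor. Then
$T=\A^n\times_{\A^b}B$ is a variety birational to $\A^n$, the
preimage $\widetilde E\subset T$ of $E$ is a prime divisor, and}
\begin{equation}\label{lift}
A(\widetilde E)=A(E),\qquad \ord_{\widetilde E}\fa=\ord_E\fb.
\end{equation}

{\bf Proof.} The morphism $T\to B$ is flat with integral fibres, so
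$T$ and the scheme-theoretic preimage $\widetilde E$ are integral.
An integral fibre is generically smooth. Therefore $g$ is smooth at
the image of the generic point of $\widetilde E$. Near that generic
point $T\to\A^n$ is a smooth base change of $B\to\A^b$, which gives
the first equality.

Replace $B$ by an affine open subset meeting $E$, on which $E$ has
an equation $\tau$. The ring of $T$ is free over the ring of $B$
with the basis $(e_\alpha)$, and $\tau$ generates a prime ideal in
it. So $\ord_{\widetilde E}f$ is the exponent of the highest power
of $\tau$ dividing $f$, that is, $\min_\alpha\ord_Ef_\alpha$. This
gives the second equality. Q.E.D.

It follows that
\begin{equation}\label{easy}
\lct(\fa)\leqslant\lct(\fb)
\end{equation}
for every admissible map. This is the ``if'' part of Corollary 1.

We use the following theorem of Ananyan and Hochster \cite[Theorem
B]{AH}. {\it Given positive integers $s,e,\eta$, there is a number
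$b_0$, independent of $n$, such that any $s$ forms in $R$ of degree
at most $e$ lie in a subalgebra $\CC[g_1,\dots,g_b]$. Here
$b\leqslant b_0$, the $g_j$ are a regular sequence of forms of
degree at most $e$, and the ring $R/(g_1,\dots,g_b)$ is regular in
codimension $\eta$.}

{\bf Lemma 1.1.} {\it The map $g$ given by this theorem is
admissible, and its critical locus has codimension at least
$\eta+1$ in $\A^n$.}

{\bf Proof.} The cone $g^{-1}(0)$ is a connected complete
intersection, regular in codimension one. So it is normal and
integral. The critical locus $Z$ is a cone, and $Z\cap g^{-1}(0)$
is the singular locus of $g^{-1}(0)$. If $Z$ is non-empty, every
component of $Z$ contains the origin, and therefore
$$
\dim Z\leqslant\dim(Z\cap g^{-1}(0))+b\leqslant(n-b-\eta-1)+b.
$$
Q.E.D. for the lemma.\vspace{0.3cm}

{\bf 1.3. Descent of the valuations.} We now prove Theorem 1. If
$n<\lambda$, the identity map has all the required properties. So
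assume that $n\geqslant\lambda$, and put $c=\lct(\fa)$.

The forms generating $\fa$ define an ideal sheaf $\overline\fa$ on
$\PP^n\supset\A^n$, and $\overline\fa(d)$ is globally generated.
For $i\geqslant 1$ let $L_i\subset\A^n$ be the hyperplane $x_i=1$.
The open set $x_i\neq 0$ is ${\mathbb G}_m\times L_i$ in $\A^n$ and
$\A^1\times L_i$ in $\PP^n$. In both cases the ideal is pulled back
from the same ideal on $L_i$. Hence $(\PP^n,\overline\fa^{\,c})$ is
log canonical.

Take $s>c$ general divisors $D_1,\dots,D_s$ given by sections of
$\overline\fa(d)$, and set
$$
\Delta=\frac cs(D_1+\dots+D_s).
$$
The pair $(\PP^n,\Delta)$ is log canonical and
$\deg\Delta=cd\leqslant\lambda$. Since $\ord_E\Delta\geqslant
c\ord_E\fa$, every divisor $E$ computing $\lct(\fa)$ is a log
canonical place of this pair.

Apply Corollary 2 with $q=\lambda$ and $N=N(\lambda)$, and let
$h\in R$ be the affine equation of $G$. Then $\deg h\leqslant
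N(\lambda+1)$, and every divisor computing $\lct(\fa)$ is a log
canonical place of the log canonical pair
\begin{equation}\label{pair}
\left(\A^n,\tfrac1N\{h=0\}\right).
\end{equation}

By Theorem 3, there are boundedly many ideals $\J(\fa^t)$ with
$t\leqslant\lambda/d$, and each has boundedly many generators of
degree at most $\lambda$. Collect the homogeneous components of
positive degree of these generators and of $h$. Their number and
degrees are bounded in terms of $\lambda$. Apply to them the
theorem of Ananyan and Hochster with $\eta=\lambda$. We get an
admissible map $g$, with $b$ and $\deg g_j$ bounded in terms of
$\lambda$, for which (iii) holds and $h=h_0\circ g$ for some
polynomial $h_0$ on $\A^b$.

{\bf Proposition 1.3.} {\it Every divisor $E$ computing $\lct(\fa)$
is a lift under $g$.}

{\bf Proof.} Let $U\subset\A^n$ be the open set where $g$ is
smooth. The centre of $E$ has codimension at most $\lambda$, by
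Proposition 1.1 applied to $\Delta$. So it meets $U$, by Lemma 1.1.
The fibres of $U\to\A^b$ are non-empty and irreducible.

Let $B_0\to\A^b$ be a log resolution of $h_0$, and
$\Sigma_0\subset B_0$ the union of the exceptional divisors and the
strict transform of $\{h_0=0\}$. Then $U_0=U\times_{\A^b}B_0$ is a
log resolution of the pair (\ref{pair}) over $U$. Since $E$ is a
log canonical place, its centre on $U_0$ is a stratum of the
preimage of $\Sigma_0$. The morphism $U_0\to B_0$ is smooth with
irreducible fibres, so this centre is the whole preimage of a
stratum of $\Sigma_0$.

If that stratum is not a divisor, let $B_1\to B_0$ be its blow up
and $\Sigma_1$ the reduced total transform of $\Sigma_0$. Blowing
up commutes with smooth base change, so
$U_1=U\times_{\A^b}B_1\to U_0$ is the blow up of the centre of $E$.
The same reasoning applies to $B_1$, and we continue. After
finitely many blow ups of its centres, $E$ appears as a divisor on
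some $U_i$ \cite[Lemma 2.45]{KM}. It is then the preimage of a
component of $\Sigma_i$. Q.E.D. for the proposition.

This proves (i). If $\widetilde E$ computes $\lct(\fa)$, then
(\ref{lift}) gives
$$
\lct(\fb)\leqslant\frac{A(E)}{\ord_E\fb}=\lct(\fa).
$$
Together with (\ref{easy}) this proves (ii). So Theorem 1 follows
from Theorems 2 and 3.


\section{Syzygies of multiplier ideals}

Here we prove Theorem 3. Nadel vanishing bounds all shifts in the
minimal free resolution (subsection 2.1), and this in turn bounds
the Betti numbers (subsection 2.2).\vspace{0.3cm}

{\bf 2.1. The shifts.} A sufficiently small increase of $t$ changes
neither $l$ nor the multiplier ideals, so we may take $t$ rational.
Let $P=\CC[x_0,\dots,x_n]$, with the irrelevant ideal ${\mathfrak
m}$. The homogenizations of the generators of $\fa$ define an ideal
sheaf $\overline\fa$ on $\PP^n$ with $\overline\fa(d)$ globally
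generated. Put
$$
I_t=\bigoplus_m H^0(\PP^n,\J(\overline\fa^{\,t})(m))\subset P.
$$
Setting $x_0=1$ in $I_t$ gives $\J(\fa^t)$.

{\bf Proposition 2.1.} {\it Every summand $P(-j)$ in the minimal
free resolution of $I_t$ satisfies $j\leqslant l$.}

{\bf Proof.} By Nadel vanishing \cite[Section 9.4]{Laz},
$$
H^i(\PP^n,\J(\overline\fa^{\,t})(m))=0\quad\mbox{for}\quad i>0,\
m+n+1>td.
$$
The local cohomology modules $H^0_{\mathfrak m}(I_t)$ and
$H^1_{\mathfrak m}(I_t)$ vanish by the definition of $I_t$. So
$H^i_{\mathfrak m}(I_t)_m=0$ for all $i$ when $m+n+1>td$. By local
duality, all modules ${\rm Ext}^i_P(I_t,P)$ vanish in degrees less
than $-td$.

Let $F_\bullet$ be the minimal resolution and $j$ its largest
shift. The dual complex $F_\bullet^\vee$ vanishes in degrees less
than $-j$, and its part of degree $-j$ is non-zero. The
differentials take values in ${\mathfrak m}F_\bullet^\vee$, so they
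are zero on this part. Hence some ${\rm Ext}^i_P(I_t,P)$ is
non-zero in degree $-j$, and $j\leqslant td$. Q.E.D.\vspace{0.3cm}

{\bf 2.2. The Betti numbers.} For integers $0=d_0<d_1<\dots<d_p$,
the {\it normalized pure table} has the entry $\pi_0=1$ in position
$(0,0)$, the entries
$$
\pi_i=\prod_{1\leqslant j\leqslant p,\ j\neq i}
\frac{d_j}{|d_j-d_i|}
$$
in the positions $(i,d_i)$ for $1\leqslant i\leqslant p$, and zeros
elsewhere. The theorem of Boij and S\"oderberg \cite{BS}, extending
that of Eisenbud and Schreyer \cite{ES}, expresses the Betti table
of any finitely generated graded module as a positive combination
of pure tables. For a cyclic module it says the following: {\it if
$I\subset P$ is a proper homogeneous ideal, the Betti table
$(\beta_{i,j})$ of $P/I$ is a convex combination of normalized pure
tables.}

{\bf Proposition 2.2.} {\it If $I_t\neq P$, the Betti numbers of
$P/I_t$ satisfy}
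$$
\sum_{j=1}^l\beta_{1,j}\binom{l}{j}^{-1}\leqslant 1,\qquad
\sum_{i,j}\beta_{i,j}\leqslant 3^l.
$$

{\bf Proof.} By Proposition 2.1, it is enough to check both
inequalities for a normalized pure table with $d_p\leqslant l$. For
$i\geqslant 1$ we have
$$
\prod_{j>i}\frac{d_j}{d_j-d_i}\leqslant
\prod_{m=d_i+1}^{l}\frac{m}{m-d_i}=\binom{l}{d_i},
$$
because all factors of the second product exceed one. For $i=1$
this is the first inequality. Next, the numbers $d_j$ with
$1\leqslant j<i$ are distinct positive integers less than $d_i$, so
$$
\prod_{1\leqslant j<i}\frac{d_j}{d_i-d_j}\leqslant
\binom{d_i-1}{i-1}\leqslant 2^{d_i}.
$$
Therefore $\sum_i\pi_i\leqslant\sum_{m=0}^l\binom lm2^m=3^l$.
Q.E.D. for the proposition.

The first inequality gives
$\sum_j\beta_{1,j}\leqslant\binom{l}{\lfloor l/2\rfloor}$. This
proves part (i) of Theorem 3, the case $I_t=P$ being trivial.

The jumping numbers $u\leqslant t$ of $\fa$ give a strictly
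decreasing chain of proper ideals $I_u$. So the Hilbert series of
the rings $P/I_u$ are pairwise distinct. By Propositions 2.1 and
2.2, each of them has the form
$$
\frac{1+a_1z+\dots+a_lz^l}{(1-z)^{n+1}}
$$
with integers $|a_j|\leqslant 3^l$. There are $(2\cdot 3^l+1)^l$
such series. Q.E.D. for Theorem 3.


\section{Construction of complements}

In this section we prove Theorem 2. We construct a birational model
of $X$ on which the relevant anticanonical class is nef (subsection
3.1). On that model we take a complement on a section of dimension
$q$ (subsection 3.2). Then we lift it to $X$ (subsection 3.3) and
check that the lift is log canonical (subsection 3.4).

Put $k=n-q$. The integer $N=N(q)$ is the one in Birkar's theorem,
quoted in subsection 3.2. Since $X$ is klt, both $K_X$ and $\Delta$
are $\QQ$-Cartier.\vspace{0.3cm}

{\bf 3.1. The birational model.} Fix a log resolution $W_0$ of
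$(X,\Delta)$. Let $E_1,\dots,E_s$ be the prime divisors on $W_0$,
exceptional or not, which are log canonical places of $(X,\Delta)$.
We allow $s=0$.

{\bf Lemma 3.1.} {\it Let $(X,\Gamma)$ be a log canonical pair for
which $E_1,\dots,E_s$ are log canonical places. Then every log
canonical place $E$ of $(X,\Delta)$ is one for $(X,\Gamma)$.}

{\bf Proof.} Let $\Delta_0$ and $\Gamma_0$ be the crepant pull
backs of the two boundaries to $W_0$. The centre of $E$ on $W_0$ is
a stratum of $\sum E_i$. It lies in no other component of
$\Delta_0$ and in no other exceptional divisor. So near its generic
point $\Delta_0=\sum E_i\leqslant\Gamma_0$. Hence the log
discrepancy of $E$ with respect to $(X,\Gamma)$ is at most zero,
and therefore is zero. Q.E.D.

Choose a rational $\varepsilon\in(0,1)$ so small that
$$
M=-(K_X+(1-\varepsilon)\Delta)-kH
$$
is ample and each $E_i$ has log discrepancy at most $1/(N+1)$ with
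respect to the klt pair $(X,(1-\varepsilon)\Delta)$. By
\cite[Corollary 1.4.3]{BCHM}, there is a projective birational
morphism $\mu\colon Y\to X$, with $Y$ being $\QQ$-factorial, whose
exceptional divisors are precisely those $E_i$ which are
exceptional over $X$. Write
$$
K_Y+\Delta_Y=\mu^*(K_X+(1-\varepsilon)\Delta),\qquad
B_Y=\frac{N}{N+1}\sum_{i=1}^sE_i.
$$
Then $\Delta_Y\geqslant B_Y$. The pair $(Y,\Delta_Y)$ is klt and
$-(K_Y+\Delta_Y)$ is nef and big. So $Y$ is of Fano type, and
therefore is a Mori dream space \cite[Corollary 1.3.2]{BCHM}. The
divisor
\begin{equation}\label{L}
L=-(K_Y+B_Y+k\mu^*H)\sim_\QQ(\Delta_Y-B_Y)+\mu^*M
\end{equation}
is big. The minimal model program for $L$ gives a birational
contraction $Y\dashrightarrow Y'$ such that the transform $L'$ of
$L$ is nef and big.

Take a common resolution $p\colon W\to Y$, $p'\colon W\to Y'$, such
that the exceptional divisors of $p$ and $p'$ together with the
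strict transform of $\Delta_Y$ have simple normal crossings. Put
$\pi=\mu\circ p$. We have
$$
p^*L=p'^*L'+F,
$$
where $F$ is effective and $p'$-exceptional. Define a divisor
$B_W$, in general not effective, by $K_W+B_W=p^*(K_Y+B_Y)+F$. Then
\begin{equation}\label{nef}
-(K_W+B_W+k\pi^*H)=p'^*L'.
\end{equation}

{\bf Proposition 3.1.} {\it The divisor $B_W$ has the following
properties:

{\rm (i)} all its coefficients are less than $1$,

{\rm (ii)} $\pi_*B_W\geqslant 0$, and the coefficient of each $E_i$
is at least $N/(N+1)$,

{\rm (iii)} all non-zero coefficients of $B'=p'_*B_W$ are equal to
$N/(N+1)$.}

{\bf Proof.} Take a general effective divisor $M_0\sim_\QQ M$. By
(\ref{L}), the divisor
$$
p^*(\Delta_Y-B_Y)+\pi^*M_0-F
$$
is $\QQ$-linearly equivalent to $p'^*L'$. Its image on $Y'$ is
effective, so it is itself effective by the negativity lemma. As
$\pi^*M_0$ and $F$ have no common component, we get $F\leqslant
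p^*(\Delta_Y-B_Y)$. Thus $K_W+B_W\leqslant p^*(K_Y+\Delta_Y)$, and
(i) follows because $(Y,\Delta_Y)$ is klt.

Part (ii) follows from $p_*B_W=B_Y+p_*F\geqslant B_Y$. Every prime
divisor on $Y'$ comes from a prime divisor on $Y$ and does not
occur in $F$. So $B'$ is the transform of $B_Y$, which gives (iii).
Q.E.D.\vspace{0.3cm}

{\bf 3.2. A complement in dimension $q$.} With the models fixed,
choose general divisors $D_1,\dots,D_k\in|H|$. Put
$$
H_i=\pi^*D_i,\qquad S_0=W,\qquad S_j=H_1\cap\dots\cap H_j,\qquad
S=S_k.
$$
The system $|\pi^*H|$ is free and big, and $k<n$. By Bertini's
theorem, $B_W+\sum H_i$ has simple normal crossing support, and
every intersection of the divisors $H_i$ is irreducible. We may
also assume that none of these intersections lies in a proper
closed subset of $W$ prescribed in advance. In particular, $\pi$
and $p'$ are isomorphisms at their generic points. Writing
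$p'^*L'$ as the sum of an ample and an effective divisor, we see
that its restriction to each $S_j$ is nef and big.

Let $H'_i=p'_*H_i$. By (\ref{nef}) and the negativity lemma,
$$
K_W+B_W+\sum H_i=p'^*\left(K_{Y'}+B'+\sum H'_i\right).
$$
By Proposition 3.1, (i), the pair $(Y',B'+\sum H'_i)$ is log
canonical, and its log canonical centres are the images of the
intersections of the $H_i$. It has simple normal crossings at their
generic points, so it is dlt.

Call the numbers $1-1/m$, for integers $m\geqslant 1$, and the
number $1$ {\it standard}. The strata of a dlt pair are normal, and
successive adjunction makes each of them a dlt pair \cite[Theorems
4.16, 4.19]{K13}. Standard coefficients remain standard at each
step. Indeed, a coefficient of the different which is less than one
has the form
$$
1-\frac1r+\frac1r\sum m_ib_i,
$$
where $r\geqslant 1$ and $m_i\geqslant 0$ are integers and the
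$b_i$ are the non-zero coefficients of the boundary
\cite[Corollary 16.7]{K92}. If the $b_i$ are standard, then
$b_i\geqslant 1/2$. So the sum $\sum m_ib_i<1$ is either zero or a
single number $1-1/m$, and the result is $1-1/r$ or $1-1/(rm)$.

We conclude that $S'=p'(S)$ is a normal variety of dimension $q$,
and carries a boundary $B_{S'}$ with standard coefficients such
that
$$
K_S+B_S=(p'|_S)^*(K_{S'}+B_{S'}),\qquad\mbox{where}\quad
B_S=B_W|_S.
$$
The pair $(S',B_{S'})$ is klt by Proposition 3.1, (i). The divisor
$-(K_{S'}+B_{S'})\sim_\QQ L'|_{S'}$ is nef and big. In particular,
$S'$ is of Fano type.

Now we use Birkar's theorem \cite[Theorem 1.7]{Bir} in the case of
standard coefficients. {\it There is an integer $N\geqslant 1$,
depending only on $q$, with the following property. Let $(Z,B)$ be
a projective log canonical pair of dimension $q$ with standard
coefficients, where $Z$ is of Fano type and $-(K_Z+B)$ is nef. Then
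there is $B^+\geqslant B$ such that $(Z,B^+)$ is log canonical and
$N(K_Z+B^+)\sim 0$.}

One integer $N$ serves all standard coefficients, so the use of the
coefficient $N/(N+1)$ in subsection 3.1 is not circular. Apply the
theorem to $(S',B_{S'})$, and let $B^+_S$ be the crepant pull back
of $B^+$ to $S$. Then $NB^+_S$ is integral, all log discrepancies
of $(S,B_S^+)$ are non-negative, and
\begin{equation}\label{compl}
B^+_S\geqslant B_S,\qquad N(K_S+B^+_S)\sim 0.
\end{equation}
\vspace{0.1cm}

{\bf 3.3. Lifting the complement.} Consider the integral divisors
$$
\Lambda=-N\left(K_W+\sum H_i\right)-\lfloor(N+1)B_W\rfloor,\qquad
G_S=NB^+_S-\lfloor(N+1)B_S\rfloor
$$
on $W$ and $S$, respectively. Rounding down commutes with
restriction to $S$, by transversality. So (\ref{compl}) gives
$G_S\sim\Lambda|_S$.

{\bf Lemma 3.2.} {\it The divisor $G_S$ is effective, and it is the
restriction of an effective divisor $G_W\sim\Lambda$ which does not
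contain $S$.}

{\bf Proof.} Let $\beta$ and $\beta^+$ be the coefficients of a
prime divisor in $B_S$ and $B^+_S$. Since $\beta<1$, we have
$$
N\beta^+\geqslant N\beta>(N+1)\beta-1.
$$
As $N\beta^+$ is an integer, it is at least
$\lfloor(N+1)\beta\rfloor$. So $G_S$ is effective.

Denote the fractional part by braces. By (\ref{nef}),
$$
\Lambda\sim_\QQ K_W+\sum H_i+\{(N+1)B_W\}+(N+1)p'^*L'.
$$
Therefore for $1\leqslant j\leqslant k$ we have
$$
\Lambda|_{S_{j-1}}-S_j\sim_\QQ K_{S_{j-1}}+
\Bigl(\{(N+1)B_W\}+(N+1)p'^*L'+\sum_{i>j}H_i\Bigr)\Big|_{S_{j-1}}.
$$
The restriction of the fractional part has simple normal crossing
support and coefficients in $[0,1)$. The restriction of the sum of
the other two terms in the brackets is nef and big. By the
Kawamata--Viehweg vanishing theorem,
$H^1(S_{j-1},\Lambda|_{S_{j-1}}-S_j)=0$. So all the restriction
maps
$$
H^0(S_{j-1},\Lambda|_{S_{j-1}})\to H^0(S_j,\Lambda|_{S_j})
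$$
are surjective, and the section defining $G_S$ lifts to $W$. Q.E.D.
for the lemma.

Put
$$
\Gamma_W=\frac1N\bigl(G_W+\lfloor(N+1)B_W\rfloor\bigr),\qquad
\Gamma=\pi_*\Gamma_W.
$$
Then $\Gamma_W|_S=B^+_S$ and $N(K_W+\Gamma_W+\sum H_i)\sim 0$.
Pushing forward and using the negativity lemma, we get
\begin{equation}\label{gamma}
N(K_X+\Gamma+kH)\sim 0,\qquad K_W+\Gamma_W=\pi^*(K_X+\Gamma).
\end{equation}
By Proposition 3.1, (ii), the divisor $\Gamma$ is effective and
each $E_i$ has coefficient at least $1$ in
$\Gamma_W$.\vspace{0.3cm}

{\bf 3.4. The singularities of the lift.} One property of $\Gamma$
remains to be checked.

{\bf Proposition 3.2.} {\it The pair $(X,\Gamma)$ is log
canonical.}

{\bf Proof.} For $k=0$ we have $S=W$ and $\Gamma_W=B^+_S$, so the
claim holds. Let $k\geqslant 1$.

By Bertini's theorem, the varieties $D_1\cap\dots\cap D_j$ are
normal, and the restriction of $(1-\varepsilon)\Delta$ makes each
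of them a klt pair. Let $\Pi=D_1\cap\dots\cap D_k=\pi(S)$. It is
not contained in the support of $\Gamma$. By (\ref{gamma}) and
adjunction, $(S,B^+_S)$ is the crepant pull back of
$(\Pi,\Gamma|_\Pi)$, so the latter pair is log canonical.

For a rational number $u\in(0,1)$ put
$$
\Theta=u\Gamma+(1-u)(1-\varepsilon)\Delta.
$$
The pair $(\Pi,\Theta|_\Pi)$ is klt. Applying inversion of
adjunction \cite[Theorem 5.50]{KM} $k$ times, we see that
$(X,\Theta)$ is klt near $\Pi$.

Suppose that $(X,\Gamma)$ is not log canonical. Then for $u$ close
to $1$ the non-klt locus $Z$ of $(X,\Theta)$ is non-empty, and it
is disjoint from $\Pi$. The linear system spanned by
$D_1,\dots,D_k$ has base locus $\Pi$. Take $r>k$ general members
$D'_1,\dots,D'_r$ of this system (they coincide if $k=1$), and put
$$
\Xi=\frac kr(D'_1+\dots+D'_r).
$$
Outside $\Pi$, adding $\Xi$ does not change the non-klt locus. At
the generic point of $\Pi$ the variety $X$ is non-singular, and
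$\Xi$ has multiplicity $k$, equal to the codimension of $\Pi$. So
the non-klt locus of $(X,\Theta+\Xi)$ is the disjoint union of $Z$
and $\Pi$. On the other hand, by (\ref{gamma}) the divisor
$$
-(K_X+\Theta+\Xi)\sim_\QQ(1-u)M
$$
is ample. This contradicts the connectedness principle. Q.E.D. for
the proposition.

So every $E_i$ has coefficient exactly $1$ in $\Gamma_W$, that is,
it is a log canonical place of $(X,\Gamma)$. By Lemma 3.1, the same
holds for all log canonical places of $(X,\Delta)$. Together with
(\ref{gamma}) this proves Theorem 2, and with it Theorem 1.

\end{document}
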